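\documentclass[12pt]{article}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\calL}{{\mathcal L}}

\begin{document}

\title{Sharp symmetry results for a mean field equation on flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the equation
\[ \Delta u+\rho\Big(\frac{e^u}{\int_T e^u}-\frac1{|T|}\Big)=0 \]
on a flat torus $T$. For every $T$ and every $\rho\le 8\pi$ we prove that all solutions are one-dimensional, and we list them. This extends a theorem of Gui and Moradifam from rectangular tori to all flat tori. On every rectangular torus we show that, for $\rho\le16\pi$, each two-dimensional solution is even and monotone in the direction of the shorter side. If the ratio $\epsilon\le1$ of the sides is at least $\frac\pi4$, such a solution is Steiner symmetric, and one-dimensional symmetry holds again for $4\pi^2/\epsilon\le\rho\le16\pi$. The constants $8\pi$ and $16\pi$ are optimal on each of these tori. The results beyond $8\pi$ rest on a Sphere Covering Inequality for non-contractible annuli.
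\end{abstract}

\section{Introduction}

Let $T=\R^2/\Lambda$ be a flat torus. This paper concerns the mean field equation
\begin{equation}\label{mf}
\Delta u+\rho\Big(\frac{e^u}{\int_T e^u}-\frac1{|T|}\Big)=0,\qquad (x,y)\in T,
\end{equation}
and its weighted version
\begin{equation}\label{mfK}
\Delta u+\rho\Big(\frac{Ke^u}{\int_T Ke^u}-\frac1{|T|}\Big)=0,\qquad (x,y)\in T.
\end{equation}
We normalize solutions by $\int_Tu=0$. We also assume $\rho>0$, since otherwise \eqref{mf} has only the zero solution. A solution is \emph{one-dimensional} if it is constant in some direction, and \emph{two-dimensional} otherwise. Up to similarity, the rectangular tori are those with fundamental domain
\[
T_\epsilon=\Big[-\frac1{2\epsilon},\frac1{2\epsilon}\Big]\times\Big[-\frac12,\frac12\Big],\qquad 0<\epsilon\le1 .
\]
For a general torus we fix a shortest nonzero vector $\gamma\in\Lambda$ and put $\epsilon(T)=|\gamma|^2/|T|$. Then $\epsilon(T_\epsilon)=\epsilon$, and the first positive eigenvalue of $-\Delta$ satisfies $\lambda_1(T)|T|=4\pi^2\epsilon(T)$.

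These equations occur in the statistical mechanics of point vortices \cite{CLMP} and as limits of Chern--Simons vortex equations \cite{Tar}. Ricciardi and Tarantello \cite{RT} found that $T_\epsilon$ carries a nonzero one-dimensional solution of \eqref{mf} exactly when $\rho>4\pi^2\epsilon$. Struwe and Tarantello \cite{ST} constructed a two-dimensional solution on the square torus for each $\rho\in(8\pi,4\pi^2)$.

The first symmetry results on $T_\epsilon$ are due to Cabr\'e, Lucia and Sanch\'on \cite{CLS} and to Lin and Lucia \cite{LL1,LL2}. Using their Sphere Covering Inequality \cite{GM1}, Gui and Moradifam \cite{GM2} then proved that all solutions on $T_\epsilon$ are one-dimensional when $\rho\le8\pi$. Their argument reflects the solution across lines, which a general lattice does not allow. For arbitrary tori, Gu, Gui, Hu and Li obtained the following result.

\medskip\noindent
{\bf Theorem A.} (\cite{GGHL}) Let $T$ be a flat torus and $\rho\le8\pi$. Every solution of \eqref{mf} is even about each of its critical points. If also $\rho\le\lambda_1(T)|T|$, then $u\equiv0$.

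\medskip
They also showed that the level sets of one-dimensional solutions are closed geodesics. To our knowledge, one-dimensional symmetry on non-rectangular tori has remained open for $\lambda_1(T)|T|<\rho\le8\pi$, which is exactly the part of the range $\rho\le 8\pi$ where nonzero solutions exist. Our first theorem settles this question.

\begin{theorem}\label{main1}
Let $T$ be any flat torus and $\rho\le8\pi$. Then every solution of \eqref{mf} is constant in the direction $\gamma$. Up to translations, there is exactly one nonzero solution for each integer $j\ge1$ with $4\pi^2j^2\epsilon(T)<\rho$, and there are no others.
\end{theorem}

On rectangular tori we can pass from $8\pi$ to the next critical value $16\pi$. Set
\[
\rho_\epsilon=\min\Big\{16\pi,\ 4\big(\sqrt\epsilon+\sqrt{\epsilon+2\pi}\big)^2\Big\}.
\]
Note that $\rho_\epsilon>8\pi$ for all $\epsilon$, and that $\rho_\epsilon=16\pi$ for $\epsilon\ge\frac\pi4$.

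\begin{theorem}\label{main2}
Let $\rho\le16\pi$, and let $u$ be a two-dimensional solution of \eqref{mf} on $T_\epsilon$, translated so that it attains its maximum at the origin. Then:
\begin{itemize}
\item[(a)] $u$ is even in $y$, and $u_y<0$ for $0<y<\frac12$;
\item[(b)] if $\rho\le\rho_\epsilon$, then $u$ is even in $x$, and $u_x<0$ for $0<x<\frac1{2\epsilon}$;
\item[(c)] $8\pi<\rho<4\pi^2/\epsilon$.
\end{itemize}
In particular, all solutions on $T_\epsilon$ are one-dimensional if $4\pi^2/\epsilon\le\rho\le16\pi$.
\end{theorem}

The constants $8\pi$ and $16\pi$ cannot be increased. Bartolucci, Gui, Hu, Jevnikar and Yang \cite{BGHJY} constructed, on any flat torus, solutions with $\rho\downarrow16\pi$ that concentrate at the origin and at a prescribed half period, and are invariant under translation by that half period. These violate (a) on every $T_\epsilon$, and the conclusions of (b) and (c) when $\epsilon\ge\frac\pi4$. The same construction on a double cover of $T$ gives two-dimensional solutions on $T$ with $\rho\downarrow8\pi$.

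\begin{corollary}\label{square}
Let $\rho<8\pi^2$. All solutions of \eqref{mf} on the square torus are one-dimensional if and only if $\rho\le8\pi$ or $4\pi^2\le\rho\le16\pi$.
\end{corollary}

Parts (a) and (b) come from the next theorem. Its counterpart for $c=0$ and $\rho\le8\pi$ is \cite[Theorem 1.2]{GM2}. In \cite[Remark 2.1]{GM2} the value $16\pi$ is reached under the extra assumption that $u$ has a second critical point in a special position.

\begin{theorem}\label{main3}
Let $T=\R^2/(\ell\Z\times\ell'\Z)$ with $\ell,\ell'>0$. Let $K$ be smooth, positive and even in $y$, with $\frac\rho{|T|}+\Delta\ln K\ge c$ for a constant $c>0$. Assume
\[
\rho\le\min\{16\pi,\ 8\pi+4\ell\sqrt c\}.
\]
If $u$ solves \eqref{mfK} and $u_y(x_0,0)=0$ for some $x_0$, then $u$ is even in $y$.
\end{theorem}

Two questions are left open. We do not know whether (b) holds up to $16\pi$ when $\epsilon<\frac\pi4$, and we do not determine the best upper bound in (c) when $\epsilon<1$.

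Theorem \ref{main1} is proved in Section 2. Section 3 extends the Sphere Covering Inequality to annuli on a cylinder. Sections 4 and 5 contain the proofs of the remaining results.

\section{Proof of one-dimensional symmetry on arbitrary tori}

If $u$ solves \eqref{mf}, then $v=u+\ln\rho-\ln\int_Te^u$ is real analytic and satisfies
\begin{equation}\label{v}
\Delta v+e^v=c:=\frac\rho{|T|},\qquad \int_Te^v=\rho .
\end{equation}
We use the Sphere Covering Inequality and its classical linear counterpart.

\medskip\noindent
{\bf Theorem B.} (\cite{GM1}, \cite{Ban,Suz}) Let $\Omega\subset\R^2$ be a bounded simply connected domain. Let $v_1,v_2,\phi$ be smooth near $\overline\Omega$, with $\Delta v_i+e^{v_i}=f>0$ on $\overline\Omega$ for $i=1,2$.
\begin{itemize}
\item[(i)] If $v_1>v_2$ in $\Omega$ and $v_1=v_2$ on $\partial\Omega$, then $\int_\Omega(e^{v_1}+e^{v_2})>8\pi$.
\item[(ii)] If $\Delta\phi+e^{v_2}\phi=0$ and $\phi>0$ in $\Omega$, and $\phi=0$ on $\partial\Omega$, then $\int_\Omega e^{v_2}>4\pi$.
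\end{itemize}
In this form, with strict inequalities, Theorem B also follows from Theorem \ref{sci} below by taking $\ell$ large.

Let $w\not\equiv0$ solve $\Delta w+qw=0$ on $T$, with $q$ smooth. Call a zero $p$ of $w$ \emph{singular} if $\nabla w(p)=0$. By \cite{Cheng}, there are finitely many singular zeros. At such a point $w$ vanishes to a finite order $k_p\ge2$, and $2k_p$ nodal arcs meet there, separating sectors of alternating sign. Thus the nodal set is a finite graph together with finitely many circles. A simply connected nodal domain will be called a \emph{nodal disc}. It lifts to a bounded simply connected domain in $\R^2$, so Theorem B can be used on it. The following count is standard; compare \cite[Section 3]{CZ}.

\begin{lemma}\label{euler}
The Euler characteristics of the nodal domains $\Omega$ of $w$ satisfy
\[
\sum_\Omega\chi(\Omega)=\sum_{p\ {\rm singular}}(k_p-1).
\]
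In particular, if $w$ has a singular zero, then it has a nodal disc.
\end{lemma}
{\bf Proof.} The nodal graph has $\sum_pk_p$ edges, so the nodal set has Euler characteristic $\sum_p(1-k_p)$. Cut $T$ along the boundary circles of a regular neighborhood of the nodal set. Since $\chi(T)=0$, the formula follows. A domain in $T$ has $\chi=1$ if it is a disc, and $\chi\le0$ otherwise. \hfill$\Box$

\medskip
The key observation is that some directional derivative of $v$ always has a singular zero. We find it with the function $P$ familiar from gradient estimates \cite{Mod}.

\begin{lemma}\label{direction}
Let $v$ solve \eqref{v} on a flat torus $T$. There are $p\in T$ and $e\in\R^2\setminus\{0\}$ such that $\partial_ev(p)=0$ and $\nabla\partial_ev(p)=0$.
\end{lemma}
{\bf Proof.} Suppose not. Then all critical points of $v$ are nondegenerate, since otherwise we could take $e$ in the kernel of $D^2v$. Let $P=\frac12|\nabla v|^2+e^v-cv$. By \eqref{v},
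\[
P_x=v_yv_{xy}-v_xv_{yy},\qquad P_y=v_xv_{xy}-v_yv_{xx}.
\]
Let $\nabla P(p)=0$ and put $e=(-v_y(p),v_x(p))$. Then $\partial_ev(p)=0$ and $\nabla\partial_ev(p)=(P_y,-P_x)(p)=0$. Hence $e=0$, that is, $\nabla v(p)=0$. Differentiating the formulas above now gives
\[
D^2P(p)=-\det\big(D^2v(p)\big)\,I .
\]
So every zero of $\nabla P$ is nondegenerate and has index $+1$. There is at least one zero, and this contradicts the Poincar\'e--Hopf theorem. \hfill$\Box$

\medskip
Next we list the one-dimensional solutions. The list is essentially known (see \cite{RT,GGHL}, and \cite{Chi} for period functions), and we include a short proof. Let $\Lambda^*=\{k\in\R^2:k\cdot\Lambda\subset\Z\}$.

\begin{lemma}\label{oned}
For any $\rho>0$, the nonzero one-dimensional solutions of \eqref{mf}, up to translations, correspond bijectively to the pairs $\pm k\in\Lambda^*\setminus\{0\}$ with $4\pi^2|k|^2|T|<\rho$. The solution corresponding to $\pm k$ is a function of $k\cdot(x,y)$ with least period $1$.
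\end{lemma}
{\bf Proof.} After a dilation, and adding a constant to $v$, we may assume $c=1$. The profile of a one-dimensional solution then solves $U''+e^U=1$. The map
\[
U\mapsto r={\rm sgn}(U)\sqrt{2(e^U-1-U)}
\]
is a diffeomorphism of $\R$. The nonconstant orbits are $U'^2+r^2=R^2$ with $R>0$, and their least periods are
\[
\tau(R)=\int_0^{2\pi}\frac{dU}{dr}(R\sin\theta)\,d\theta .
\]
A computation gives
\[
\frac{dU}{dr}=\frac r{e^U-1},\qquad \frac{d^3U}{dr^3}=\frac{re^UH(U)}{(e^U-1)^5},
\]
where $H=e^{2U}+4e^U-5-2U(2e^U+1)$. Since $H(0)=0$ and $H'=4e^U(\sinh U-U)$, we have $H>0$ for $U\ne0$. Thus $dU/dr$ is positive and strictly convex. It equals $1$ at $r=0$ and exceeds $|r|$ for $r<0$. Hence $\tau$ increases strictly from $2\pi$ to $\infty$.

A profile of least period $\tau$ in the unit direction $n$ is $\Lambda$-periodic if and only if $k=n/\tau\in\Lambda^*$. The condition $\tau>2\pi$ reads $4\pi^2|k|^2<c$. Profiles are even about their maxima, so $k$ and $-k$ give the same solution up to translation. \hfill$\Box$

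\medskip\noindent
{\bf Proof of Theorem \ref{main1}.} Place a maximum point of $v$ at the origin. We first recall why $v$ is even, as stated in Theorem A. The function $w(z)=v(z)-v(-z)$ solves a linear equation $\Delta w+qw=0$, and $w(0)=0$, $\nabla w(0)=0$. If $w\not\equiv0$, it has a nodal disc $D$. Since $w$ is odd, $D$ and $-D$ are disjoint. Theorem B(i) then gives $\rho\ge\int_D(e^{v(z)}+e^{v(-z)})>8\pi$, which is false.

Now take $e$ from Lemma \ref{direction}. The function $\phi=\partial_ev$ is odd and solves $\Delta\phi+e^v\phi=0$. If $\phi\not\equiv0$, it has a nodal disc $D$ by Lemma \ref{euler}, and $-D$ is a nodal disc of the opposite sign. By Theorem B(ii),
\[
\rho\ge\int_De^v+\int_{-D}e^v>8\pi .
\]
Hence $\phi\equiv0$, and $u$ is one-dimensional.

Let $k$ be as in Lemma \ref{oned}. Hermite's inequality $|\gamma|^2\le\frac2{\sqrt3}|T|$ gives
\[
(k\cdot\gamma)^2<\frac\rho{4\pi^2}\cdot\frac2{\sqrt3}\le\frac4{\pi\sqrt3}<1 .
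\]
So the integer $k\cdot\gamma$ vanishes. The nonzero vectors of $\Lambda^*$ orthogonal to $\gamma$ form one pair of length $j|\gamma|/|T|$ for each $j\ge1$. Lemma \ref{oned} now gives the stated list. \hfill$\Box$

\section{The Sphere Covering Inequality on cylinders}

Fix $\ell,c>0$. Let $\calC=\C/\ell\Z$, with coordinate $z=x+iy$, and set
\[
\beta=\min\{4\pi,\ 2\ell\sqrt c\}.
\]
Call a bounded domain in $\calC$ \emph{admissible} if it is a topological disc, or a topological annulus that is not contractible in $\calC$.

\begin{theorem}\label{sci}
Let $\Omega\subset\calC$ be admissible. Let $v_1,v_2,\phi$ be smooth near $\overline\Omega$, with $\Delta v_i+e^{v_i}=f\ge c$ on $\overline\Omega$ for $i=1,2$.
\begin{itemize}
\item[(i)] If $v_1>v_2$ in $\Omega$ and $v_1=v_2$ on $\partial\Omega$, then $\int_\Omega(e^{v_1}+e^{v_2})>2\beta$.
\item[(ii)] If $\Delta\phi+e^{v_2}\phi=0$ and $\phi>0$ in $\Omega$, and $\phi=0$ on $\partial\Omega$, then $\int_\Omega e^{v_2}>\beta$.
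\end{itemize}
\end{theorem}

Thus an annulus carries the full constant $8\pi$ as soon as $c\ell^2\ge4\pi^2$. A different inequality of Alexandrov--Bol type on cylinders was recently used by Chen and Zhang \cite{CZ} for singular equations of total mass at most $4\pi$. The new ingredient here is the following lemma, in which the positivity of $c$ compensates for the topology.

\begin{lemma}\label{iso}
Let $\omega\subset\calC$ be admissible with smooth boundary, and let $h\in C^\infty(\overline\omega)$ satisfy $\Delta h\ge c$. Then
\[
\Big(\int_{\partial\omega}e^{h/2}\Big)^2>\beta\int_\omega e^h .
\]
\end{lemma}
{\bf Proof.} Put $d=\max\{\ell,2\pi/\sqrt c\}$ and $\kappa=d/\ell\ge1$, so that $\beta=4\pi/\kappa$. Define
\[
k(z)=\frac{\sin\pi z}{\pi z}\cdot\frac{\sin(\pi z/2)}{\pi z/2},\qquad
\calK(z)=\sum_{n\in\Z}\Big|k\Big(\frac{z+n\ell}d\Big)\Big|^2 .
\]

\emph{Step 1. We show that}
\begin{equation}\label{kernel}
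\calK(x+iy)\le\kappa\,e^{cy^2/8},\quad\hbox{with strict inequality for }y\ne0 .
\end{equation}
We have $k(z)=\int p(\xi)e^{2\pi i\xi z}d\xi$, where $p(\xi)=\min\{1,(\frac32-2|\xi|)_+\}$. With $X=x/d$ and $Y=y/d$, it follows that $|k(X+iY)|^2=\int\Gamma(\sigma)e^{2\pi i\sigma X}d\sigma$, where
\[
\Gamma(\sigma)=\frac12\int p\Big(\frac{\eta+\sigma}2\Big)p\Big(\frac{\eta-\sigma}2\Big)e^{-2\pi\eta Y}d\eta .
\]
The function $\Gamma$ is even, nonnegative, and zero for $|\sigma|\ge\frac32$. For $1\le\sigma\le\frac32$ the product of the two factors $p$ equals $((\frac32-\sigma)^2-\eta^2)_+$, so $\Gamma$ is nonincreasing on $[1,\infty)$. By Poisson summation,
\[
\calK(x+iy)=\kappa\sum_{j\in\Z}\Gamma(j\kappa)e^{2\pi ij\kappa X}
\le\kappa\big(\Gamma(0)+2\Gamma(1)\big)=\kappa\int B(\eta)e^{-2\pi\eta Y}d\eta,
\]
where $B(\eta)=\frac12p(\eta/2)^2+(\frac14-\eta^2)_+$. Explicitly, $B=\frac34-\eta^2$ for $|\eta|\le\frac12$, and $B=\frac12(\frac32-|\eta|)_+^2$ for $|\eta|\ge\frac12$. This is the threefold convolution of the indicator function of $[-\frac12,\frac12]$. Therefore
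\[
\calK(x+iy)\le\kappa\Big(\frac{\sinh\pi Y}{\pi Y}\Big)^3\le\kappa\,e^{\pi^2Y^2/2},
\]
and the last inequality is strict for $Y\ne0$. Since $d^2\ge4\pi^2/c$, we obtain \eqref{kernel}.

\emph{Step 2. Carleman's inequality in two variables.} Let $D\subset\C$ be a Jordan domain with piecewise smooth boundary. Let $F$ be holomorphic in $D\times D$ and continuous on its closure. Then
\begin{equation}\label{carleman}
4\pi\int_D|F(z,z)|^2\le\int_{\partial D}\int_{\partial D}|F(z,\zeta)|^2|dz||d\zeta| .
\end{equation}
The proof is that of \cite{Car}. Let $\varphi$ map the unit disc conformally onto $D$. Since $\partial D$ is rectifiable, $(\varphi')^{1/2}$ lies in the Hardy space $H^2$. Hence
\[
F(\varphi(z),\varphi(\zeta))\,\varphi'(z)^{1/2}\varphi'(\zeta)^{1/2}=\sum_{i,j\ge0}a_{ij}z^i\zeta^j
\]
lies in $H^2$ of the bidisc. The left side of \eqref{carleman} is $4\pi^2\sum_n\frac1{n+1}|\sum_{i+j=n}a_{ij}|^2$, and the right side is $4\pi^2\sum|a_{ij}|^2$. The Cauchy--Schwarz inequality gives \eqref{carleman}.

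\emph{Step 3. If $g\in C^\infty(\overline\omega)$ is harmonic, then}
\begin{equation}\label{periodic}
4\pi\int_\omega e^g\le\int_{\partial\omega}\int_{\partial\omega}e^{(g(z)+g(\zeta))/2}\,\calK(z-\zeta)\,|dz||d\zeta| .
\end{equation}
Let $\tilde\omega\subset\C$ be a component of the preimage of $\omega$. It is simply connected, so $e^g=|G|^4$ with $G$ holomorphic in $\tilde\omega$ and continuous up to the boundary. Put
\[
F(z,\zeta)=G(z)G(\zeta)\,k\big((z-\zeta)/d\big),
\]
so that $|F(z,z)|^2=e^{g(z)}$. If $\omega$ is a disc, \eqref{periodic} follows from \eqref{carleman} with $D=\tilde\omega$.

If $\omega$ is an annulus, join its boundary circles by a smooth transversal crosscut, and lift this to an arc $J$ in $\tilde\omega$. Apply \eqref{carleman} to the part $D$ of $\tilde\omega$ between $J$ and $J+N\ell$. The left side is $4\pi N\int_\omega e^g$. On the right, the pairs with $z,\zeta\in\partial\tilde\omega$ contribute at most $N$ times the right side of \eqref{periodic}. The pairs with a point on $J$ or $J+N\ell$ contribute $O(1)$, because $|G|$ is bounded and $\calK$ is bounded on horizontal strips. Divide by $N$ and let $N\to\infty$.

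\emph{Step 4. Conclusion.} Replacing $h$ by the solution of $\Delta h=c$ with the same boundary values can only increase $h$. So we may assume $\Delta h=c$. For $t\in\R$ apply \eqref{periodic} to $g=h-\frac c2y^2+ty$. Then integrate against $(2\pi c)^{-1/2}e^{-t^2/2c}dt$, under which $e^{ty}$ has mean $e^{cy^2/2}$. Write $y'={\rm Im}\,\zeta$. Since $\frac c8(y+y')^2-\frac c4(y^2+y'^2)=-\frac c8(y-y')^2$, we get
\[
4\pi\int_\omega e^h\le\int_{\partial\omega}\int_{\partial\omega}e^{(h(z)+h(\zeta))/2}\,e^{-c(y-y')^2/8}\,\calK(z-\zeta)\,|dz||d\zeta| .
\]
The boundary $\partial\omega$ is not contained in one horizontal circle. So by \eqref{kernel} the right side is strictly less than $\kappa(\int_{\partial\omega}e^{h/2})^2$. \hfill$\Box$

\medskip
From here we follow the level set method of Bandle and Suzuki \cite{Ban,Suz}, in the form given by Gui, Hang and Moradifam \cite{GHM}.

\medskip\noindent
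{\bf Proof of Theorem \ref{sci}.} We start with two facts about a smooth function $w$ on an admissible domain, with $w>0$ and $\Delta w<0$ inside and $w=0$ on the boundary.

First, for a regular value $t>0$, each component of $\{w>t\}$ is smooth and admissible. Indeed, a boundary circle of such a component that is contractible in $\calC$ bounds a disc in the domain. On this disc $w>t$ by the minimum principle, so the disc is the component. If no boundary circle is contractible, the component is a non-contractible annulus.

Second, the critical set of $w$ has measure zero, since $D^2w=0$ almost everywhere on it. So for smooth bounded $g$ the function $m(t)=\int_{\{w>t\}}e^g$ is absolutely continuous, by the coarea formula. For almost every $t\in(0,\max w)$,
\begin{equation}\label{coarea}
-m'(t)\int_{\{w>t\}}(-\Delta w)=\int_{\{w=t\}}\frac{e^g}{|\nabla w|}\int_{\{w=t\}}|\nabla w|\ge\Big(\int_{\{w=t\}}e^{g/2}\Big)^2 .
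\end{equation}

We claim that every smooth admissible $\omega\subset\subset\Omega$ satisfies
\begin{equation}\label{bol}
2\Big(\int_{\partial\omega}e^{v_2/2}\Big)^2>M(2\beta-M),\qquad M=\int_\omega e^{v_2}.
\end{equation}
Let $\Delta h=f$ in $\omega$ with $h=v_2$ on $\partial\omega$. Then $w=v_2-h$ satisfies $-\Delta w=e^{v_2}$ and is positive. Put $A(t)=\int_{\{w>t\}}e^h$ and $m(t)=\int_{\{w>t\}}e^{v_2}$, so that $m'=e^tA'$. By \eqref{coarea} and Lemma \ref{iso}, applied to each component, $-A'm>\beta A$. Hence
\[
\big(2\beta e^tA-m(2\beta-m)\big)'=2e^t(\beta A+mA')<0 .
\]
The differentiated function vanishes at $t=\max w$, so $2\beta A(0)>M(2\beta-M)$. Another application of Lemma \ref{iso} gives \eqref{bol}. Since $M(2\beta-M)$ is subadditive, \eqref{bol} also holds for finite unions of such domains with disjoint closures.

For (i), take $w=v_1-v_2$ and $m_i(t)=\int_{\{w>t\}}e^{v_i}$. Then $m_1'=e^tm_2'$. By \eqref{coarea} and \eqref{bol}, $-2m_2'(m_1-m_2)>m_2(2\beta-m_2)$. So $Z=e^tm_2(2\beta-m_2)-m_1(2\beta-m_1)$ satisfies
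\[
Z'=e^t\big(m_2(2\beta-m_2)+2m_2'(m_1-m_2)\big)<0,\qquad Z(\max w)=0 .
\]
Thus $Z=(m_1-m_2)(m_1+m_2-2\beta)$ is positive at $t=0$, which proves (i).

For (ii), take $w=\phi$, $m(t)=\int_{\{\phi>t\}}e^{v_2}$ and $I(t)=\int_{\{\phi>t\}}e^{v_2}\phi$. Then $I'=tm'$ and $-2m'I>m(2\beta-m)$. So $Z=tm(2\beta-m)+2(m-\beta)I$ satisfies $Z'=m(2\beta-m)+2m'I<0$ and $Z(\max\phi)=0$. Hence $Z(0)>0$, that is, $m(0)>\beta$. \hfill$\Box$

\section{Proof of the symmetry results on rectangular tori}

{\bf Proof of Theorem \ref{main3}.} The function $v=u+\ln K+\ln\rho-\ln\int_TKe^u$ satisfies $\int_Te^v=\rho$ and
\[
\Delta v+e^v=\frac\rho{|T|}+\Delta\ln K\ge c .
\]
The reflection $v(x,-y)$ solves the same equation. Suppose that $w=v(x,y)-v(x,-y)$ is not identically zero. It vanishes on the boundary of the cylinder $C=\{0<y<\ell'/2\}$, and its nodal domains outside $C$ are the mirror images of those in $C$. The point $p=(x_0,0)$ is a singular zero. So Lemma \ref{euler} gives
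\begin{equation}\label{count}
\sum_{\Omega\subset C}\chi(\Omega)\ge1 ,
\end{equation}
and $C$ contains a nodal disc $D$.

We claim that $C$ contains a second admissible nodal domain. Suppose not. Then $D$ is the only nodal disc in $C$. By \eqref{count} all other nodal domains in $C$ are annuli, and they must be contractible in $C$. Fix a core curve in each annulus; it bounds a disc in $C$. Since $w$ takes both signs near each of its zeros, this disc contains another nodal domain. Passing to an innermost one, we see that every core curve surrounds $D$. In particular any two core curves are nested.

Now $p$ lies in the closures of two nodal domains $\Omega^+,\Omega^-\subset C$ of opposite signs. Both reach $\partial C$, so neither is surrounded by a core curve of the other. This is impossible, whether both are annuli or one of them is $D$. The claim follows.

Apply Theorem B(i) on $D$ and Theorem \ref{sci}(i) on the second domain. This gives
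\[
\rho=\int_C\big(e^{v(x,y)}+e^{v(x,-y)}\big)>8\pi+2\beta=\min\{16\pi,\ 8\pi+4\ell\sqrt c\},
\]
contrary to the assumption. \hfill$\Box$

\medskip\noindent
{\bf Proof of Theorem \ref{main2} (a) and (b).} Here $K\equiv1$ and $c=\rho\epsilon$. For $r>0$, the inequality $\rho\le8\pi+4\sqrt{\rho r}$ is equivalent to $\rho\le4(\sqrt r+\sqrt{r+2\pi})^2$. The last expression increases with $r$ and equals $16\pi$ at $r=\frac\pi4$. For horizontal lines we have $\ell=1/\epsilon$ and $r=1/\epsilon\ge1$, so Theorem \ref{main3} applies for all $\rho\le16\pi$. For vertical lines we have $\ell=1$ and $r=\epsilon$, so it applies for $\rho\le\rho_\epsilon$.

Thus $u$ is symmetric about every horizontal line that contains a zero of $u_y$. In particular it is even in $y$. Suppose $u_y(x_0,y_0)=0$ with $0<y_0<\frac12$. Then $2y_0\in(0,1)$ is a period of $u$ in $y$. Since $u_y\not\equiv0$, the least period is $1/j$ for an integer $j\ge2$. So $u$ solves \eqref{mf} on a quotient torus with parameter $\rho/j\le8\pi$. By Theorem \ref{main1} it is one-dimensional, which we have excluded.

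Hence $u_y$ has no zero in $0<y<\frac12$. It is negative there because the origin is a maximum point. This proves (a), and the same argument in $x$ proves (b). \hfill$\Box$

\begin{remark}
Solutions with $\rho\le8\pi$ are also one-dimensional on every flat Klein bottle. Such a solution lifts to a rectangular torus, with parameter $2\rho\le16\pi$ and $v(x+\frac\ell2,-y)=v(x,y)$. The function $w$ above then satisfies $w(x+\frac\ell2,y)=-w(x,y)$. If $w\not\equiv0$, it has a singular zero on $y=0$, and its nodal discs in $C$ come in pairs. This gives $2\rho>16\pi$. So $w\equiv0$, $v$ has period $\frac\ell2$ in $x$, and Theorem \ref{main1} applies.
\end{remark}

\section{Steiner symmetric solutions}

\begin{definition}
A function $u$ on $T_\epsilon$ is strictly Steiner symmetric if it is even in $x$ and in $y$, with $u_x<0$ for $0<x<\frac1{2\epsilon}$ and $u_y<0$ for $0<y<\frac12$.
\end{definition}

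The next result does not assume $\rho\le16\pi$.

\begin{theorem}\label{steiner}
If \eqref{mf} has a strictly Steiner symmetric solution on $T_\epsilon$, then $\rho<4\pi^2/\epsilon$.
\end{theorem}

Move the origin to the minimum point, and rescale so that $\Delta v+e^v=1$. The half periods become $\pi/\sqrt\lambda$ and $\pi/\sqrt\mu$, where
\[
\lambda=\frac{4\pi^2\epsilon}\rho,\qquad\mu=\frac{4\pi^2}{\epsilon\rho}.
\]
On $R=(0,\pi/\sqrt\lambda)\times(0,\pi/\sqrt\mu)$ we use the variables
\[
s=\frac{1-\cos\sqrt\lambda\,x}\lambda,\qquad t=\frac{1-\cos\sqrt\mu\,y}\mu .
\]
Since $v$ is analytic and even across the sides of $R$, it is an analytic function of $(s,t)$ on the closed rectangle. By Hopf's lemma, $v_s=v_x/s_x$ and $v_t=v_y/t_y$ are positive there. Define
\begin{align*}
\calL_{mn}={}&s(2-\lambda s)\partial_s^2+(2m+1)(1-\lambda s)\partial_s-\lambda m^2\\
&+t(2-\mu t)\partial_t^2+(2n+1)(1-\mu t)\partial_t-\mu n^2 .
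\end{align*}
Direct differentiation shows that $\calL_{00}=\Delta$, $\partial_s\calL_{mn}=\calL_{m+1,n}\partial_s$, $\partial_t\calL_{mn}=\calL_{m,n+1}\partial_t$, and
\begin{equation}\label{conj}
s_x^mt_y^n\,\calL_{mn}F=\Big(\Delta-\frac{m(m-1)}{s_x^2}-\frac{n(n-1)}{t_y^2}\Big)\big(s_x^mt_y^nF\big).
\end{equation}

We also use $v_{xy}-\frac12v_xv_y$, a multiple of the imaginary part of the classical expression $v_{zz}-\frac12v_z^2$ attached to Liouville's equation. It satisfies
\[
\Delta\big(v_{xy}-\tfrac12v_xv_y\big)=-e^vv_{xy}-\nabla v_x\cdot\nabla v_y=-(e^v+\Delta v)v_{xy}=-v_{xy}.
\]
Put $N=v_sv_t$ and $Q=v_{st}-\frac12N$. By \eqref{conj}, the last identity becomes
\begin{equation}\label{Q}
-\calL_{11}Q=v_{st}=Q+\tfrac12N .
\end{equation}

\begin{lemma}\label{positive}
On the closed rectangle, $\partial_s^m\partial_t^nv\ge0$ for $m+n\ge1$, and $\partial_s^m\partial_t^nQ\ge0$ for all $m,n\ge0$.
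\end{lemma}
{\bf Proof.} We first prove a maximum principle: if $m+n\ge2$, $q\in\{0,e^v\}$, and $F$ is a smooth function of $(s,t)$ on the closed rectangle with $(\calL_{mn}+q)F\le0$, then $F\ge0$.

By symmetry assume $m\ge1$. Let $\xi=s_x^mt_y^nF$ and $\xi^-=\max\{-\xi,0\}$. On each side of $R$, either $\xi$ or its normal derivative vanishes. Multiply the inequality by $s_x^mt_y^n\xi^-$, use \eqref{conj}, and integrate in $x,y$. This gives
\[
\int_R|\nabla\xi^-|^2-e^v(\xi^-)^2\le0 .
\]
The function $\psi=\xi^-/v_x=s_x^{m-1}t_y^nF^-/v_s$ is Lipschitz. Since $\Delta v_x+e^vv_x=0$ in $R$ and $v_x\partial_\nu v_x=0$ on $\partial R$, the last integral equals $\int_Rv_x^2|\nabla\psi|^2$. So $\psi$ is constant. It vanishes on a side of $R$ because $m\ge2$ or $n\ge1$. Hence $F\ge0$.

Now let $m+n\ge2$ and differentiate $\calL_{00}v+e^v=1$. We find that $-(\calL_{mn}+e^v)\partial_s^m\partial_t^nv$ equals $e^v$ times a polynomial with nonnegative coefficients in the derivatives of $v$ of orders $1,\dots,m+n-1$. The first assertion follows by induction. By \eqref{Q},
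\[
-\calL_{m+1,n+1}\,\partial_s^m\partial_t^nQ=\partial_s^{m+1}\partial_t^{n+1}v\ge0,
\]
which gives the second. \hfill$\Box$

\medskip\noindent
{\bf Proof of Theorem \ref{steiner}.} Suppose $\rho\ge4\pi^2/\epsilon$. Then $\lambda\le1$ and $\mu\le1$, and we use nothing else about $\lambda$ and $\mu$. Let $F_{mn}$ denote the coefficient of $s^mt^n$ in the Taylor series of a function $F$ at $(0,0)$. Write
\[
v=v_{00}+as+bt+\tfrac16\alpha_1a^2s^2+(1+\eta)ab\,st+\tfrac16\alpha_2b^2t^2+\cdots,
\]
where $a,b>0$. Exchanging the variables if necessary, we assume $a\le b$. Put
\[
S=a+b,\qquad E=e^{v_{00}},\qquad \delta=1-\alpha_1,\qquad \tau_i=1+\eta+\tfrac13\alpha_i .
\]
The equation at the origin gives $E=1-S$, so $S<1$. For $(m,n)\ne(0,0)$ it gives
\[
(\lambda m^2+\mu n^2)v_{mn}=(e^v)_{mn}+(m+1)(2m+1)v_{m+1,n}+(n+1)(2n+1)v_{m,n+1}.
\]
All terms are nonnegative by Lemma \ref{positive}. We therefore get valid inequalities by replacing $\lambda,\mu$ with $1$ and dropping terms on the right. The cases $(m,n)=(1,0),(2,0),(3,0)$ yield
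\begin{gather}
\delta a\ge\eta b,\label{e1}\\
(4-E)\alpha_1\ge3E+\frac{90v_{30}+6v_{21}}{a^2},\qquad 9v_{30}\ge\tfrac16Ea^3(1+\alpha_1).\label{e2}
\end{gather}
By \eqref{e2} and its analogue for $(0,2)$, we have $\alpha_i\ge\frac{3E}{4-E}\ge1-\frac43S$. Hence
\begin{equation}\label{e3}
\tau_i\ge\tfrac43+\big(\eta-\tfrac12S\big),\qquad i=1,2 .
\end{equation}

The Taylor coefficients of \eqref{Q} satisfy
\begin{multline*}
\big(\lambda(m+1)^2+\mu(n+1)^2-1\big)Q_{mn}\\
=\tfrac12N_{mn}+(m+1)(2m+3)Q_{m+1,n}+(n+1)(2n+3)Q_{m,n+1}.
\end{multline*}
In the same way we obtain
\begin{align*}
Q_{00}&\ge\tfrac12N_{00}+3Q_{10}+3Q_{01}, & 7Q_{11}&\ge\tfrac12N_{11},\\
4Q_{10}&\ge\tfrac12N_{10}+3Q_{11}, & 4Q_{01}&\ge\tfrac12N_{01}+3Q_{11}.
\end{align*}
Here $N_{00}=ab$, $N_{10}=a^2b\tau_1$, $N_{01}=ab^2\tau_2$, and
\[
N_{11}\ge(1+\eta)^2a^2b^2+2av_{12}+2bv_{21}.
\]
Since $v_{st}=Q+\frac12N$, it follows that
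\begin{equation}\label{e4}
\eta\ge\tfrac38(a\tau_1+b\tau_2)+\frac{9N_{11}}{28ab},\qquad
2v_{21}\ge\tfrac58a^2b\tau_1,\qquad 2v_{12}\ge\tfrac58ab^2\tau_2 .
\end{equation}
By \eqref{e3} and \eqref{e4}, $\eta-\frac12S\ge\frac38S(\eta-\frac12S)$. Thus $\eta\ge\frac12S$ and $\tau_i\ge\frac43$. Returning to \eqref{e4}, we get $2v_{21}\ge\frac56a^2b$ and $2v_{12}\ge\frac56ab^2$. Then $N_{11}\ge\frac83a^2b^2$, and so $\eta\ge\frac12S+\frac67ab$. With \eqref{e1} and $a\le b$, this gives
\begin{equation}\label{e5}
\delta\ge b\big(1+\tfrac67a\big).
\end{equation}

On the other hand, \eqref{e2} now implies $(3+S)(1-\delta)\ge3E+\frac52b+\frac53Ea(2-\delta)$. Since $E=1-S$, this is the same as
\[
\delta\big(3+S-\tfrac53a+\tfrac53Sa\big)\le\tfrac23a+\tfrac32b+\tfrac{10}3Sa .
\]
Using $2a\le S\le2b$ and \eqref{e5}, and dividing by $b$, we arrive at
\[
\big(1+\tfrac67a\big)\big(3+\tfrac13a+\tfrac{10}3a^2\big)\le\tfrac{13}6+\tfrac{20}3a .
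\]
Equivalently, $120a^3+152a^2-158a+35\le0$. But this cubic equals
\[
120a\big(a-\tfrac13\big)^2+\big(232a^2-\tfrac{514}3a+35\big),
\]
which is positive for $a>0$ because $(514/3)^2<172^2<4\cdot232\cdot35$. This contradiction proves the theorem. \hfill$\Box$

\medskip\noindent
{\bf Proof of Theorem \ref{main2} (c).} The lower bound follows from Theorem \ref{main1}. If $4\pi^2/\epsilon\le\rho\le16\pi$, then $\epsilon\ge\frac\pi4$ and $\rho_\epsilon=16\pi$. By (a) and (b), $u$ is strictly Steiner symmetric, which contradicts Theorem \ref{steiner}. \hfill$\Box$

\medskip\noindent
{\bf Proof of Corollary \ref{square}.} Theorem \ref{main2} excludes two-dimensional solutions in the two stated ranges. For $8\pi<\rho<4\pi^2$ there is a nonzero solution by \cite{ST}, and it is two-dimensional by Lemma \ref{oned}. The torus $\R^2/\Z^2$ is a double cover of the square torus with periods $(\frac12,\pm\frac12)$. Lifting these solutions from the smaller torus gives two-dimensional solutions for $16\pi<\rho<8\pi^2$. \hfill$\Box$

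\end{document}
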